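\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\word}[1]{\langle #1\rangle}

\title[A linkage theorem for delta-matroids]{A linkage theorem for delta-matroids represented over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The vital linkage theorem of Robertson and Seymour bounds the width of a graph in which some terminals can be joined up in only one way. We prove its analogue for delta-matroids represented by symmetric, skew-symmetric or Hermitian matrices over a finite field, a setting that includes the delta-matroids of all ribbon graphs. If such a delta-matroid is fragile with respect to a fixed minor, then it is encoded by a word over a bounded alphabet. We deduce that these fragile delta-matroids have representations of bounded linear rank-width, that they are well-quasi-ordered, and that any two delta-matroids have only finitely many intertwines representable over a given finite field. The proof uses no structure theorem for graphs or matroids.
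\end{abstract}

\maketitle

\section{Overview}

Chun, Moffatt, Noble and Rueckriemen~\cite{CMNR1,CMNR2} showed that minors of ribbon graphs correspond to minors of binary delta-matroids, and argued that embedded graphs should guide the structure theory of delta-matroids. The ultimate test of this programme is whether the main theorems on graph minors extend to representable delta-matroids. Here we extend one of them.

A set of $k$ disjoint paths in a graph is a \emph{vital linkage} if it covers every vertex and no other set of disjoint paths joins the same pairs of ends. Robertson and Seymour~\cite{RS} used their structure theorem to prove that such a graph has width bounded in terms of $k$. Their result underlies the algorithm for testing minors. Kawarabayashi and Wollan~\cite{KW} gave a shorter proof, and Cavallaro et al.~\cite{CGKTW} recently improved the bound.

The corresponding notion for delta-matroids is fragility. A delta-matroid $D$ is \emph{$N$-fragile} if it has a minor isomorphic to $N$, but there is no element $e$ for which both $D\backslash e$ and $D/e$ have one. An \emph{intertwine} of $N_1$ and $N_2$ is a minor-minimal delta-matroid having minors isomorphic to both. We obtain the following, where representations may be symmetric, skew-symmetric or Hermitian.

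\begin{theorem}\label{t.intro}
Let $\F$ be a finite field and let $N$, $N_1$ and $N_2$ be delta-matroids.
\begin{enumerate}
\item The $N$-fragile $\F$-representable delta-matroids have representations of bounded linear rank-width, and are well-quasi-ordered under minors.
\item Up to isomorphism, $N_1$ and $N_2$ have only finitely many $\F$-representable intertwines.
\end{enumerate}
\end{theorem}

For matroids, the width bound is the Bounded Canopy Conjecture of Geelen, Gerards and Whittle (see~\cite{GH,MWZ}). It belongs to their announced programme for Rota's Conjecture~\cite{GGW}, which rests on their matroid structure theory. For delta-matroids, the closest earlier results are those of Oum~\cite{Oum}, who proved well-quasi-ordering at bounded rank-width, and of Lee and Oum~\cite{LO}, who intertwined connectivities for pivot-minors. We do not settle Oum's question of whether all $\F$-representable delta-matroids are well-quasi-ordered. Our proof uses compactness and gives no explicit bounds.

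In Section~\ref{s.back} we state our main result, a theorem about matrices. In Section~\ref{s.germs} we pass to an infinite counterexample and find arbitrarily long grid-like strips in it. We then follow a dichotomy familiar from graphs in surfaces. Either strands can be made to cross, which is the subject of Section~\ref{s.lines}, or a strip behaves like the vertex of a ribbon graph with boundedly many edges, which is the subject of Section~\ref{s.bands}. Theorem~\ref{t.intro} is deduced in Section~\ref{s.app}.

\section{Background on delta-matroids}\label{s.back}

\subsection{Representations}

We use the notation of~\cite{CMNR2} for deletion, contraction and the twist $D*X$. Fix a finite field $\F$, an automorphism $a\mapsto\bar a$ of order at most two, and $\varepsilon=\pm1$. Call a $V\times V$ matrix $A$ \emph{self-adjoint} if $A_{wz}=\varepsilon\overline{A_{zw}}$ for all $z,w$. The sets $S$ for which the principal submatrix $A[S]$ is non-singular are the feasible sets of a delta-matroid $D(A)$~\cite{Bou,BH}. Twists of such delta-matroids are \emph{$\F$-representable}. By pivoting, if $D$ is representable and $X$ is feasible, then $D*X=D(A)$ for some self-adjoint $A$. The delta-matroid of every ribbon graph is representable over $\mathrm{GF}(2)$ (see~\cite{CMNR1}).

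When $A[S]$ is non-singular we write $A/S$ for its Schur complement. For $Z$ disjoint from $S$ we have
\begin{equation}\label{e.schur}
\det A[S\cup Z]=\det A[S]\,\det (A/S)[Z].
\end{equation}

\subsection{Lettered matrices}

A possibly infinite self-adjoint matrix $A$ is \emph{lettered} by a colouring $\chi$ of $V$ if $V$ has a linear order such that, for $z\le w$, the entry $A_{zw}$ depends only on $(\chi(z),\chi(w))$. It is \emph{$t$-lettered} if $t$ colours suffice. In that case $A[X,V-X]$ has rank at most $t$ for every initial segment $X$, so $A$ has linear rank-width at most $t$. The following is the matrix form of a result on letter graphs.

\begin{lemma}[Petkov\v{s}ek~\cite{Pet}]\label{l.higman}
Finite $t$-lettered matrices, with elements labelled from a finite set, are well-quasi-ordered under principal submatrices. Only finitely many finite matrices are minimal subject to not being $t$-lettered.
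\end{lemma}
\begin{proof}
A labelled $t$-lettered matrix is described by a word and one of finitely many tables, so Higman's Lemma~\cite{Hig} gives the first statement. Adding one element to a $t$-lettered matrix gives a $(t|\F|+1)$-lettered matrix. Hence the minimal matrices form an antichain in a well-quasi-order.
\end{proof}

We can now state our main result. The set $Q$ plays the role of the terminals, and $S$ that of a rerouting.

\begin{theorem}\label{t.main}
For every finite field $\F$ and integer $k$ there is an integer $t$ with the following property. Let $A$ be a finite self-adjoint $V\times V$ matrix over $\F$, and let $Q\subseteq V$ with $|Q|=k$. Suppose that $(A/S)[Q]\ne A[Q]$ for every non-empty $S\subseteq V-Q$ with $A[S]$ non-singular. Then $A$ is $t$-lettered.
\end{theorem}

\section{Chains and germs}\label{s.germs}

Until the end of Section~\ref{s.bands} we suppose that Theorem~\ref{t.main} fails for some $\F$ and $k$. Put $U=\F^k$. A \emph{system} is a self-adjoint $E\times E$ matrix $A$ together with a nowhere-zero map $u\colon E\to U$. A \emph{detour} is a finite non-empty set $S\subseteq E$ and a map $x\colon S\to U$, possibly zero, such that $x$ sums to zero on each fibre of $u$ and
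\[u_z+\sum_{w\in S}A_{zw}x_w=0\qquad\text{for all }z\in S.\]

\begin{lemma}\label{l.system}
There is a system with no detour whose matrix is not $t$-lettered for any $t$.
\end{lemma}
\begin{proof}
Let $A$ and $Q$ satisfy the hypothesis of Theorem~\ref{t.main}, and put $u_z=A[z,Q]$ for $z\notin Q$. If $u_z=0$, then row $z$ is zero. Indeed, if $A_{zz}\neq0$ then $S=\{z\}$ violates the hypothesis, and if $A_{zz}=0\ne A_{zw}$ then $S=\{z,w\}$ does. Deleting $Q$ and the zero rows therefore leaves a system.

Suppose that it has a detour $(S,x)$. Regard $u$ and $x$ as $S\times Q$ matrices, and write $^*$ for conjugate transpose. Let $S'$ index a column basis of $A[S]$. Then $S'$ is non-empty, and $A[S']$ is non-singular because $A$ is self-adjoint. Choose $x'$ supported on $S'$ with $A[S]x'=A[S]x=-u$. Then
\[u^*x'=-\varepsilon x^*A[S]x'=-\varepsilon x^*A[S]x=u^*x=0.\]
Hence $(A/S')[Q]=A[Q]+\varepsilon u^*x'=A[Q]$, a contradiction.

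So there are finite systems without detours that need arbitrarily many letters. Take an ultraproduct of them. It has no detour, and for each $t$ it contains one of the finitely many minimal matrices of Lemma~\ref{l.higman}.
\end{proof}

We fix such a system from now on.

\begin{lemma}\label{l.periodic}
Let $(z^n_a)_{a\in I}$, for $n\geq 1$, be disjoint finite tuples of distinct elements. Suppose that $u(z^n_a)$ and $B_{ab}=A(z_a^n,z_b^n)$ are independent of $n$, and that $C_{ab}=A(z^n_a,z^m_b)$ is independent of $n<m$. Then $I$ has a linear order such that $B_{ab}=C_{ab}$ whenever $a\le b$.
\end{lemma}
\begin{proof}
Otherwise the digraph of non-zero entries of $L=B-C$ has a directed cycle, possibly a loop. Restrict $I$ to a shortest one, so that $L$ is non-singular. Put $X_0=0$ and define $X_n\in U^I$ by
\[u+LX_n-\varepsilon L^*X_{n-1}=0.\]
This iterates a permutation of a finite set, so $X_m=0$ for some $m\ge1$. Give the $n$th tuple the values $x=X_n-X_{n-1}$, for $n\le m$. On that tuple, $u+Ax$ equals
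\[u+\varepsilon C^*X_{n-1}+B(X_n-X_{n-1})-CX_n=0,\]
so we have a detour.
\end{proof}

\begin{lemma}\label{l.chains}
The set $E$ can be partitioned into finitely many linearly ordered sets, called \emph{chains}, such that $u$ and $A$ are constant on each chain, and the block of $A$ between two chains takes at most two values and is monotone, in a fixed direction, in each argument.
\end{lemma}
\begin{proof}
We claim that some finite colouring refining $u$ letters every set of at most $12$ elements. If not, choose for each such colouring $\chi$ a minimal tuple $(z^\chi_a)$ that it fails to letter. Take an ultrafilter on the colourings that contains the set of refinements of each one. For almost all $\chi$, the length of the tuple, its matrix $B$, its $u$-values and the relation $\chi(z^\chi_a)=\chi(z^\chi_b)$ are the same. Denote this relation by $a\approx b$. No coordinate is almost always a fixed element $z$. For almost every $\chi$ gives $z$ its own colour and determines its row, so $z$ could be placed first in an order for the other elements.

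Put $C_{ab}=\lim_\chi\lim_{\chi'}A(z^\chi_a,z^{\chi'}_b)$. Any fixed finite colouring almost always agrees on equivalent coordinates, so $C_{ab}$ depends only on the $\approx$-classes of $a$ and $b$. Choosing tuples one after another gives a sequence as in Lemma~\ref{l.periodic}. That lemma shows that almost every tuple is lettered by its colouring, and the claim follows.

Take the colour classes as chains. Testing on at most six elements shows that $A$ is constant on each class, that each block has at most two values, and that the sets on which the rows of a block take a given value are nested. So each class $b$ defines a total quasi-order on a class $a$. Any two non-trivial such quasi-orders are both strict on some pair. They agree on all such pairs or disagree on all of them, since two pairs and four distinguishing elements form a lettered set. Likewise, using twelve elements, the resulting signs are multiplicative over any three quasi-orders. After reversing some of them, they therefore have a common linear refinement.
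\end{proof}

Consider the Boolean algebra generated by the convex subsets of the chains. A \emph{germ} is a non-principal ultrafilter of this algebra. The germs form a compact space. Concretely, a germ is one side of a cut in a chain, where that side has no extreme element. It has a base of \emph{tails}, which are convex sets shrinking towards the cut.

For germs $\xi$ and $\eta$, define $C$ and $\gamma$ by
\[C(\xi,\eta)=\lim_{z\to\xi}\lim_{w\to\eta}A_{zw},\qquad
C(\xi,\eta)+\gamma(\xi,\eta)=\lim_{w\to\eta}\lim_{z\to\xi}A_{zw}.\]
Think of \emph{time} as running along the tails towards the cuts. Then $A_{zw}$ is $C$ if $w$ is much later than $z$, and is $C+\gamma$ if $w$ is much earlier. We also allow \emph{backward} time, for which the two limits are interchanged. In either case $\gamma(\eta,\xi)=-\varepsilon\overline{\gamma(\xi,\eta)}$ and $\gamma(\xi,\xi)=0$. We call $\xi$ and $\eta$ \emph{adjacent} if $\gamma(\xi,\eta)\ne0$.

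As $z\to\xi$, the threshold of row $z$ in a given chain moves monotonically. It either stabilises or converges to a germ, which is then the only neighbour of $\xi$ in that chain. This gives two facts.
\begin{enumerate}
\item[(G1)] Two germs are non-adjacent if and only if $A$ is constant between some tails of them. In particular, adjacency is a closed relation.
\item[(G2)] A germ $\xi$ has at most one neighbour in each chain. Given tails of its neighbours, the rows indexed by some tail of $\xi$ all agree outside those tails.
\end{enumerate}

\begin{lemma}\label{l.box}
Let $\Gamma$ be a finite connected set of germs. There are disjoint tails $T_\xi$, for $\xi\in\Gamma$, and a linear order on their union, in which each tail is cofinal and has its forward order, such that for $z\in T_\xi$ and $w\in T_\eta$,
\[A_{zw}=\begin{cases}C(\xi,\eta)&\text{if }z\le w,\\ C(\xi,\eta)+\gamma(\xi,\eta)&\text{if }z>w.\end{cases}\]
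\end{lemma}
\begin{proof}
On small tails of adjacent germs, the formula prescribes which of $z$ and $w$ comes first, compatibly with the orders of the tails. We must show that these prescriptions are acyclic on sufficiently small tails. By monotonicity, a shortest cycle has at most one element in each tail. If there were cycles in arbitrarily small tails, we could choose infinitely many of the same shape, each much later than the one before. This contradicts Lemma~\ref{l.periodic}. Cofinality follows from connectivity.
\end{proof}

We call this ordered set a \emph{box} for $\Gamma$. Its final segments are boxes with arbitrarily small tails. Two germs lying in the tails of a box are \emph{simultaneous} if they determine the same side of the same cut of the box. The formula gives a third fact.
\begin{enumerate}
\item[(G3)] Germs in $T_\xi$ and $T_\eta$ are adjacent if and only if they are simultaneous and $\xi$ is adjacent to $\eta$. With time given by the box, they then have the same $C$ and $\gamma$ as $\xi$ and $\eta$.
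\end{enumerate}

\begin{lemma}\label{l.infinite}
The graph of germs has an infinite component.
\end{lemma}
\begin{proof}
Suppose not. By (G2), each component has a box in which the rows of any one tail agree outside the box. By compactness, finitely many such boxes $\B_1,\dots,\B_n$ and finitely many singletons cover $E$. List $\B_1$, then $\B_2-\B_1$, and so on, each in its box order, and put the singletons last. Colour an element by the tails containing it and by its entries with one representative of each tail, and give each singleton its own colour. This letters $A$, contrary to Lemma~\ref{l.system}.
\end{proof}

\section{Lines and crossings}\label{s.lines}

A path of germs is the matrix analogue of a strip of grid in an embedded graph. In this section we record the strands running through such a strip by an element of a free product. We then show that anything which lets strands cross produces a detour.

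\subsection{Lines, moves and words}

A \emph{line} is an induced path $(v_i)_{i\in\mathbb Z}$ of germs, with a direction of time and scalars $r_i,s_i\in\F^\times$ such that
\[r_{i-1}\gamma(v_{i-1},v_i)s_i=1,\qquad r_{i+1}\gamma(v_{i+1},v_i)s_i=-1.\]
Such scalars can always be chosen recursively. We topologise lines by recording, for each $i$, the germ $v_i$, the direction of time on its chain, and $r_i$ and $s_i$.

A limit of finite induced paths is an induced path. Indeed, it is connected by (G1). In a box for it, the germs of a nearby path are simultaneous, so they lie in distinct tails and (G3) applies. Hence the space of lines is compact, and by Lemma~\ref{l.infinite} it is non-empty.

Fix a minimal non-empty closed set $\X$ of lines that is invariant under shifting by two. Let $\Lambda$ be the closed set of germs on these lines. By minimality, the even shifts of any line in $\X$, in either direction, are dense in $\X$. A \emph{variant} is a line with germs in $\Lambda$ whose set of germs differs finitely from that of a line in $\X$. Thus a variant meets each non-empty open subset of $\Lambda$ infinitely often in both directions.

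Let $\Gamma$ be a finite connected set of germs with a direction of time. A \emph{field} is a map $y\colon\Gamma\to U$. A \emph{move} consists of choosing $\xi$ with $y(\xi)=0$ and an \emph{amount} $t\in U$, and adding $\gamma(\eta,\xi)t$ to every $y(\eta)$. This is a vector-valued relative of the lit-only $\sigma$-game. Moves are reversible. The \emph{total} of a sequence of moves assigns to each germ the sum of its amounts.

Now take one or two such sets $\Gamma_1,\Gamma_2$, and a map $x$ from their disjoint union to $U$. Its \emph{initial field} is
\[y(\xi)=u(\xi)+\sum_\eta C(\xi,\eta)x(\eta).\]
Between the two sets, $C$ means the limiting entry when the element for $\Gamma_2$ is much nearer to its cut. By (G1), the formula is unambiguous and locally constant at any germ not adjacent to the support of $x$.

\begin{lemma}\label{l.realise}
Suppose that $x$ sums to zero on each chain. Then there are no sequences of moves in the sets $\Gamma_i$, not all empty, that start from the initial field and have total $x$.
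\end{lemma}
\begin{proof}
Represent the moves by distinct elements of small tails, spaced far apart in the order of time, with those for $\Gamma_2$ much nearer to their cuts. Give each element the amount of its move. At each of these elements, $u+Ax$ is the initial field plus the effect of the earlier moves in the same set, which is zero. This is a detour.
\end{proof}

On a line we use the coordinates $Y_i=r_iy(v_i)$ and $x(v_i)=s_iX_i$. Moves with total $X$ then add $\partial X$ to $Y$, where $(\partial X)_i=X_{i+1}-X_{i-1}$.

Let $W=U_0*U_1$ be the free product of two copies of the additive group $U$, and let $\Pi$ be the kernel of $W\to U\times U$. For a finite or finitely supported sequence $Y$, let $\word Y$ be the ordered product of the $Y_i$, with $Y_i$ taken in $U_{i\bmod 2}$.

\begin{lemma}\label{l.words}
Two sequences $Y,Y'$ on a finite interval are related by moves at interior positions if and only if $\word Y=\word{Y'}$. The total of the moves is determined by $Y'-Y$.
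\end{lemma}
\begin{proof}
A move at $i$ needs $Y_i=0$ and transfers an arbitrary amount between $Y_{i-1}$ and $Y_{i+1}$, so it preserves the product. Transferring everything leftwards produces the reduced word followed by zeros, preceded by one zero if parity requires. Finally, $\partial$ is injective on finitely supported sequences.
\end{proof}

The next lemma is an algebraic shortcut. It frees as much room as we like, at the price of an error in $[\Pi,\Pi]$.

\begin{lemma}\label{l.shortcut}
On every variant there is a non-zero finitely supported $X$ such that the corresponding $x$ sums to zero on each chain, and its initial field $Y$ has the following properties.
\begin{enumerate}
\item It vanishes at a germ of $\Lambda$ not adjacent to the support. Hence it vanishes infinitely often in both directions along every variant.
\item On every sufficiently large interval, $\word{Y+\partial X}\word Y^{-1}\in[\Pi,\Pi]$.
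\end{enumerate}
\end{lemma}
\begin{proof}
Take infinitely many disjoint even translates of an interval of length $4|U|^2+1$, and call them windows. Pass to a subsequence such that the word $\word{(r_iu(v_i))}$ from the start of one window up to the start of the next lies in $\Pi$. By compactness we may also assume that the windows lie in one box and have the same tails, times and scalars. They are not simultaneous, so we can choose three, $J_1,J_2,J_3$, in order of time.

Take $X^0$ supported at distance at least two from the ends of a window. Let $X$ be $X^0$ on $J_1$ and $-X^0$ on $J_3$. Write $z=(r_iu(v_i))$ for the common sequence on the windows, and put $z'=z+\partial X^0$. By Lemma~\ref{l.box}, $Y$ equals $z$ on $J_1$ and equals $z'$ on $J_2$ and $J_3$. So adding $\partial X$ just interchanges the contents of $J_1$ and $J_3$.

Let $b$ be the product of $Y$ between $J_1$ and $J_3$. The image of $\word z b$ in $U\times U$ is an additive function of $X^0$. For each $n\in\{4,8,\dots,4|U|^2\}$, the choice $X^0_{n-1}=z_n$ makes $z'_n=0$. By the pigeonhole principle, the sum of some non-empty set of these choices has $\word zb\in\Pi$. Then $\word{z'}b\in\Pi$ as well. These two elements commute modulo $[\Pi,\Pi]$, which gives (2). The zero in $J_2$ gives (1).
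\end{proof}

\subsection{Germs next to a line}

Let $\ell$ be a line. For a germ $\omega$ put
\[e^\omega_n=r_n\gamma(v_n,\omega),\qquad f^\omega_n=\gamma(\omega,v_n)s_n.\]
Both sequences are supported exactly on the neighbours of $\omega$. For finitely supported $Y$ put $P_n(Y)=Y_{n-1}+Y_{n-3}+\cdots$, so that $P(\partial X)=X$.

Let $\Omega$ be a finite set of germs off $\ell$, and consider fields on $\ell\cup\Omega$ with finite support. Moves on $\ell$ preserve $g=\word Y$ and the quantities
\[c_\omega=y(\omega)-\sum_nf^\omega_nP_n(Y)\qquad(\omega\in\Omega).\]
By Lemma~\ref{l.words} they connect all fields with the same $(g,c)$. A move at $\xi\in\Omega$ with amount $t$ adds $e^\xi t$ to $Y$ and adds $\delta(\omega,\xi)t$ to $c_\omega$, where
\[\delta(\omega,\xi)=\gamma(\omega,\xi)-\sum_nf^\omega_nP_n(e^\xi).\]
By placing extra letters far away, we may multiply the words in any sequence of moves on the right by an element of $W$, and on the left by an element of $\Pi$.

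Let $M(c)$ be the set of $g\in\Pi$ such that $(1,c)$ can be turned into $(g,c)$ by moves whose total on $\Omega$ is zero. It follows that $M(c)$ is a normal subgroup of $\Pi$. For a normal subgroup $M$ of $\Pi$, put
\[Z(M)=\{h\in W: w^{-1}h^{-1}wh\in M\text{ for all }w\in\Pi\}.\]
This is the group of elements that normalise $M$ and act trivially on $\Pi/M$.

Suppose that $(h,c')$ is reachable from $(1,c)$, and let $w\in\Pi$. Write $h=w^{-1}\cdot h\cdot h^{-1}wh$ and reverse the moves on the middle factor. We reach $(w^{-1}h^{-1}wh,c)$, so $h\in Z(M(c))$. Consequently,
\begin{equation}\label{e.ratio}
g'g^{-1}\in Z(M(c))\quad\text{whenever the words $g$ and $g'$ are reachable from }(1,c).
\end{equation}

For $\omega$ adjacent to $\ell$, let $R_\omega$ be the set of all elements $\word{z+e^\omega t}\word z^{-1}$. Its normal closure in $W$ contains $\Pi$. To see this, let $v_i$ be the first neighbour of $\omega$ and put $a=e_i^\omega t$. If $z=0$ gives the element $j$, then a single letter $b$ at position $i+1$ gives $aba^{-1}jb^{-1}$. So the two factors of $W$ commute in the quotient.

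We will use these moves when the field does not have finite support, but has infinitely many zeros in both directions. Fix an interval containing the neighbours of $\Omega$, and compute $c$ from the restriction of the field to this interval. By Lemma~\ref{l.words} we can clear any number of positions on each side of the interval. So any finite sequence of moves as above can be carried out on a sufficiently long segment of $\ell$.

\begin{lemma}\label{l.delta}
Let $\ell$ be a variant, and let $\omega$ and $\xi$ be germs off $\ell$, possibly equal, with $\omega$ adjacent to $\ell$. Then $\delta(\omega,\xi)=0$.
\end{lemma}
\begin{proof}
Suppose not, and put $\Omega=\{\omega,\xi\}$. Moves on $\ell$ can give a germ adjacent to $\ell$ any field value. If $\xi$ is not adjacent to $\ell$, then it is adjacent to $\omega$, and a move at $\omega$ can give it any value. So we can move at $\xi$ by any amount, and every value of $c_\omega$ is reachable.

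Given $g_1$ and $z$, reach the value of $c_\omega$ for which $y(\omega)=0$ when the current word is displayed as $g_1\word zg_2$. Then move at $\omega$. By~\eqref{e.ratio}, $Z(M(c))$ contains every conjugate of $R_\omega$, and hence contains $\Pi$. Thus $[\Pi,\Pi]\subseteq M(c)$ for every $c$.

Now take $X$ from Lemma~\ref{l.shortcut}. We can turn $Y$ into $Y+\partial X$ with total zero on $\Omega$. The total on $\ell$ is then $X$, contrary to Lemma~\ref{l.realise}.
\end{proof}

The lemma also applies to $\ell$ reversed. Call a component of $\Lambda$ a \emph{leaf}.

\begin{lemma}\label{l.levels}
The leaf of a line $\ell\in\X$ is a disjoint union of finite \emph{levels} $\theta_i\ni v_i$. Germs in consecutive levels are adjacent, and germs in levels further apart are not. Every line in the leaf runs through the levels in order, using one germ from each.
\end{lemma}
\begin{proof}
We work with an arbitrary variant and germs of $\Lambda$ off it. If the first neighbour of $\xi$ is $v_j$, then $P_n(e^\xi)$ is zero for $n\le j$ and non-zero for $n=j+1$. So Lemma~\ref{l.delta} gives the following, together with its mirror image.
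\begin{quote}
$(*)$ Let $v_i$ be the last neighbour of $\omega$. If $\xi$ has no neighbour before $v_i$, then $\omega$ and $\xi$ are non-adjacent. If its first neighbour is $v_{i-1}$, then they are adjacent.
\end{quote}
Let $v_i$ and $v_j$ be the first and last neighbours of $\omega$. Taking $\xi=\omega$ shows that $j\ne i+1$. Suppose that $j\ge i+3$, and reroute the line through $\omega$. The only neighbour of $v_{i+1}$ on the new variant is $v_i$, by the case just excluded. Then $(*)$ says that $v_{i+1}$ is not adjacent to $v_{i+2}$, which is false. Hence $j\in\{i,i+2\}$.

Suppose that $j=i$. By $(*)$ and its mirror image, every neighbour of $\omega$ in $\Lambda$ is adjacent to $v_{i-1}$ and $v_{i+1}$. As $\omega$ lies on a line, $\Lambda$ contains an induced path $\zeta,\omega',\omega,\omega''$. Rerouting, we may assume that $v_i=\omega'$. Then $\zeta$ and $\omega''$ are off the line, and by symmetry $\zeta$ has no neighbour after $v_{i+1}$. For $n\le i+1$, the value $P_n(e^{\omega''})$ is non-zero only when $n=i$. So Lemma~\ref{l.delta} makes $\zeta$ adjacent to $\omega''$, a contradiction.

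Thus $j=i+2$, and we put $\omega$ in $\theta_{i+1}$. The statements about adjacency follow from $(*)$, which also shows that the levels exhaust the leaf. A line with two germs in one level would contain a common neighbour of them in an adjacent level. Being induced, it could then never leave these two levels.
\end{proof}

For $\omega\in\theta_i$, the sequence $P(e^\omega)$ vanishes for $n<i$. For $n>i$ it agrees with a $2$-periodic sequence $\kappa(\omega)$, whose values are the sums of $e^\omega$ over the two parities. We call $\omega$ \emph{special} if $\kappa(\omega)\neq0$.

The defining equations of a line show that $s_n/\overline{r_n}$ is $2$-periodic, and $f_n^\omega=-\varepsilon\overline{e^\omega_n}s_n/\overline{r_n}$. So $\omega$ is special if and only if $f^\omega$ has a non-zero sum over one of the parities. Let $K$ be the span of all the $\kappa(\omega)$, over all lines in $\X$.

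\begin{lemma}\label{l.K}
The space $K$ has dimension at most one.
\end{lemma}
\begin{proof}
Suppose that $\omega_1$ and $\omega_2$, next to lines $\ell_1$ and $\ell_2$ of $\X$, give independent sequences. Write $M_i(c)$ for the group defined above with $\Omega=\{\omega_i\}$. We first show that $M=M_2(c_2)M_1(c_1)$ contains $[\Pi,\Pi]$, for all $c_1$ and $c_2$.

As $\omega_i$ is special, for any $z$ we can display $1$ as $g_1\word zg_2$ with $g_1$ chosen so that $y(\omega_i)=0$. By~\eqref{e.ratio}, $Z(M)$ therefore contains a conjugate of each element of $R_{\omega_1}\cup R_{\omega_2}$. In particular it maps onto $W/\Pi$. It contains $M$ and so is normalised by $\Pi$. Hence it is normal in $W$, and so contains $\Pi$, as required.

We now share the error in Lemma~\ref{l.shortcut} between the two lines. Reversing time throughout $\X$ if necessary, assume that $\ell_1$ has backward time. Take $X$ and $Y$ on $\ell_1$ from that lemma. Let $J_0$ be an interval containing the support of $\partial X$ and the neighbours of $\omega_1$. It determines $c_1$. For each of the finitely many $c\in U$, choose $g_c$ such that on $J_0$
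\[g_c\in M_1(c_1)\word Y\qquad\text{and}\qquad\word{Y+\partial X}\in M_2(c)g_c.\]
Extend $J_0$ to an interval $J$ with enough zeros that, for every $c$, the word on $J_0$ can be changed to $g_c$ within $J$, with room to spare.

Choose an interval $J'$ of $\ell_2$ that approximates $J$ closely but is distinct from it. It lies in a box for $J\cup\{\omega_1\}$, is later than $J$, and is not adjacent to it. For $X'$ supported in the interior of $J$, place $X+X'$ on $J$ and $-X'$ on $J'$. The initial field on $J\cup\{\omega_1\}$ does not depend on $X'$. On $J'$ it is
\[Y'=Y+\partial X+\partial X'.\]
If $J'$ is close enough to $J$, then $X'$ does not affect a previously chosen zero of $Y$ far from $J$. So $\ell_2$ has infinitely many zeros in both directions.

On $\ell_2$ we can insert any element of $M_2(c)$ just before the factor corresponding to $J_0$. Here $c$ is determined by $y(\omega_2)$ and by sums of field values, so
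\[c=c_0+\sum_j\lambda_jX'_j\]
for some constants $c_0\in U$ and $\lambda_j\in\F$. Choose $X'$ so that $\word{Y'}$ is $\word Y$ with the factor on $J_0$ replaced by $g_{c_0}$. If some $\lambda_j$ is non-zero, use the spare room to arrange that $Y'_j=0$. Then $X'_j$ can be altered freely without changing $\word{Y'}$, so we may assume that $c=c_0$.

Now moves on $J\cup\{\omega_1\}$ turn $Y$ into $Y'$. Moves on $\omega_2$ and a long segment of $\ell_2$ turn $Y'$ into $Y+\partial X$ on $J'$ and restore everything else. The totals are $X+X'$ and $-X'$, contrary to Lemma~\ref{l.realise}.
\end{proof}

\section{Bands}\label{s.bands}

A long segment of a line repeatedly runs parallel to itself. We show that it does so along boundedly many bands, as the boundary of the vertex does in a one-vertex ribbon graph with boundedly many edges. We then use Higman's Lemma to route the strands of a short segment through a longer one. The use of parallel classes of strands is familiar from linkages in surfaces (see, for example,~\cite{Maz}).

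For a finitely supported $x$ on the leaf of $\ell\in\X$, put $P_n(x)=\sum_\xi P_n(e^\xi)x(\xi)$. The \emph{state} of $x$ at $i$ is the triple $(P_{i-1},P_i,P_{i+1})$ modulo the restrictions of the sequences in $K\otimes U$. It depends only on the values of $x$ on $\theta_{i-1}\cup\theta_i\cup\theta_{i+1}$. It determines
\begin{equation}\label{e.field}
r_i\sum_\xi\gamma(v_i,\xi)x(\xi)=P_{i+1}(x)-P_{i-1}(x).
\end{equation}
Its two \emph{edge states} are $(P_{i-1},P_i)$ and $(P_i,P_{i+1})$, again modulo $K\otimes U$.

\begin{lemma}\label{l.states}
For two lines of $\X$ in the same leaf, the states at a given level determine one another by a linear isomorphism. The same holds for edge states.
\end{lemma}
\begin{proof}
Let $\mathcal F$ be the space of functionals $\sum f_nP_n$ with $f$ finitely supported and orthogonal to $K$. States and edge states record the members of $\mathcal F$ supported on three or two given levels. So it suffices to show that $\mathcal F$ is the same for both lines.

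By Lemma~\ref{l.delta}, $\gamma(\omega,\cdot)=\sum f_n^\omega P_n$ for every $\omega$ in the leaf. Subtracting the mirror image of this identity shows that $f^\omega$ is orthogonal to $\kappa(\xi)$ for every $\xi$ in the leaf. The $f^{v_i}$ span the finitely supported sequences orthogonal to all $2$-periodic ones. Hence, if the leaf has a special germ, Lemma~\ref{l.K} shows that $\mathcal F$ is the span of the functionals $\gamma(\omega,\cdot)$, which does not involve the line.

There is no special germ precisely when the functionals $\gamma(\omega,\cdot)$ in each level are proportional, so this too is independent of the line. In that case the coordinates $P_n$ for the two lines differ, after matching levels, by non-zero factors. These factors are $2$-periodic by~\eqref{e.field}, and we must show that they preserve $K$. This is clear if $K=0$. Otherwise shift both lines in step, by even amounts, so that they converge and the first limit has a special germ. By (G1) and (G3), the limits lie in one leaf and are related by the same factors. The previous case now applies.
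\end{proof}

Fix $\ell\in\X$ and consider the segment $[1,m]$. Each position $i$ has two \emph{ports}, $(i,-)$ and $(i,+)$, which we think of as lying just before and just after $v_i$ in time. Given sequences $P^-$ and $P^+$ supported in $[3,m-2]$, assign to $(i,\pm)$ the state $(P^\pm_{i-1},P^\pm_i,P^\pm_{i+1})$, and put
\[X=P^+-P^-,\qquad Y^\pm_i=r_iu(v_i)+(\partial P^\pm)_i.\]
A \emph{band} is a pairing, in the same or opposite order, of two disjoint intervals of ports, each having a constant sign.

\begin{lemma}\label{l.bands}
There are an integer $n$ and a finite partition of $\Lambda$ into \emph{cells}, refining the chains, with the following property. For every $m$, all but at most $n$ ports can be paired in at most $n$ bands that avoid the first and last three positions. Moreover, each pair can be given a linear isomorphism between its two state spaces, so that the following hold.
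\begin{enumerate}
\item Each isomorphism induces isomorphisms of edge states, and consecutive pairs in a band induce the same one on their common edge.
\item Suppose that paired ports have corresponding states, that unpaired ports have state zero, and that $\sum s_iX_i=0$ over each cell. Then the initial field of $X$ on $[1,m]$ is $Y^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take nine consecutive levels of a leaf, numbered $-4,\dots,4$. A box for them is \emph{good} if it is small enough that the following hold for the tails of levels $-2,\dots,2$. First, the rows of each such tail agree at all germs of $\Lambda$ outside the box. Secondly, a line of $\X$ that meets such a tail follows some line of $\X$ in that leaf through all nine levels, with the same tails, time and scalars. Good boxes exist by (G2), Lemma~\ref{l.levels} and compactness, since $\Lambda$ is closed.

A \emph{visit} to a good box is a position $i\in[1,m]$ with $v_i$ in a tail of level $0$. Distinct visits are not simultaneous, as $\ell$ is induced. So the box orders its visits, and hence their ports. The facing ports of consecutive visits are \emph{partners} in that box. Lemma~\ref{l.states} gives an isomorphism between their state spaces, which we negate if the two visits have opposite times. It is determined by the scalars of the two visits and the values of $\gamma$ between the tails that they follow.

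Cover $\Lambda$ by the level $0$ tails of finitely many good boxes $\B_1,\dots,\B_q$. Pair two ports if their positions visit the same boxes $\B_j$ and they are partners in all of these, with the same isomorphism.

We claim that this pairing has boundedly many exceptions. Let $\theta_0$ be any level of any leaf, and let $d\in\{-1,0,1\}$. If $\theta_d$ meets the level $0$ tails of $\B_j$, then goodness and (G3) show that $\theta_d$ consists of all the germs of $\Lambda$ in those tails that are simultaneous with one of them. So we can choose a good box $\B$ around $\theta_0$ so small that, for each $j$ and $d$, its visits shifted by $d$ levels either avoid $\B_j$ or form an interval of the visits to $\B_j$. Apart from the first and last ports of $\B$, and those affected by the ends of $[1,m]$, partners in $\B$ are then paired, and so are their neighbours along $\ell$. By (G3), all the isomorphisms involved are those computed in the leaf of $\theta_0$, so they satisfy (1).

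Finitely many such boxes $\B$ cover $\Lambda$, independently of $m$. Discarding boundedly many pairs therefore leaves boundedly many bands satisfying (1).

For a germ in a level $0$ tail of $\B_j$, the entry towards any germ $\eta$ of $\Lambda$ is a locally constant function of $\eta$, plus the term $\gamma$ of Lemma~\ref{l.box} if $\eta$ is earlier in $\B_j$. Choose the cells so that these finitely many functions are constant on each cell. Under the hypothesis of (2) they contribute nothing to the initial field.

Define the \emph{true state} of a port in $\B_j$ to be the state of the part of $x$ carried by the visits before that port, negated if the time of its visit is opposite to that of the box. By~\eqref{e.field}, the true state at $(i,-)$ gives the initial field at $v_i$ by the same formula that defines $Y_i^-$. The true state is zero at the first port, corresponds across partners, and increases by $(X_{i-1},X_i,X_{i+1})$ from $(i,-)$ to $(i,+)$. The assigned states obey the same three rules, since partners are either paired or both unpaired. So the two agree, by induction along $\B_j$.
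\end{proof}

We can now prove Theorem~\ref{t.main}.

\begin{proof}[Proof of Theorem~\ref{t.main}]
We first describe how to fill part of a band. Traverse it in a fixed direction, keeping a \emph{register} that contains
\begin{itemize}
\item the last two values of $P^\pm$ on each side of the band;
\item for each side and parity, the sum of the values of $Y^\pm$ so far;
\item for each cell, the contribution so far to $\sum s_iX_i$.
\end{itemize}
Suppose that the edge states in the register correspond, and consider the next pair of ports. If its position on the first side is even, choose the next value of $P^\pm$ on that side so that $Y^\pm$ vanishes at the port. If the position is odd, do this on the second side instead. There is then a unique next value on the other side that makes the two states correspond.

The same rule recovers the old register from the new one. So the step is injective, and we extend it to a permutation of the finite set of registers.

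Label each port by its parity, its cell, $r_i$ and $s_i$. Label each pair by the labels of its ports, its isomorphism, its permutation, and the product of the permutations of all earlier pairs in its band. Record also the product over each whole band. For infinitely many $m$, these recorded products, the arrangement of the bands and unpaired ports, and the labels of the unpaired ports are the same. By Higman's Lemma, there are $m<m'$ among them such that each labelled band for $m$ is a subword of the corresponding band for $m'$. The labels ensure that the permutations over each omitted stretch multiply to the identity.

Define $P^\pm$ on $[1,m']$ by filling each omitted stretch, starting from the zero register, and by putting $P^\pm=0$ elsewhere. Each stretch ends with the zero register. Hence the hypotheses of Lemma~\ref{l.bands}(2) hold, and $Y^-$ is the initial field of $X$.

On either side of an omitted stretch, the values of $Y^\pm$ of one parity vanish and those of the other parity sum to zero. So the stretch contributes nothing to the product in $W$. The remaining ports carry the values $r_iu(v_i)$ of the segment $[1,m]$, in order and with the same parities. Therefore $\word{Y^-}=\word{Y^+}$.

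By Lemma~\ref{l.words}, there are moves from $Y^-$ to $Y^+$ with total $X$. As $m'>m$, some stretch was omitted, so $Y^-$ or $Y^+$ has an interior zero. Inserting a move of amount zero there makes the sequence non-empty. This contradicts Lemma~\ref{l.realise}, and completes the proof.
\end{proof}

\section{Fragile delta-matroids and intertwines}\label{s.app}

It remains to translate Theorem~\ref{t.main} into the language of delta-matroids. There are finitely many choices of $\varepsilon$ and of the automorphism, so we may keep them fixed.

\begin{proof}[Proof of Theorem~\ref{t.intro}]
Let $D$ be representable with ground set $V$, and consider a minor of $D$ on a set $Q$. There is a feasible set $X$ such that this minor is obtained by contracting $X-Q$ and deleting $V-(X\cup Q)$. Write $D*X=D(A)$. Suppose that $S\subseteq V-Q$ is non-empty, that $A[S]$ is non-singular, and that $(A/S)[Q]=A[Q]$. By~\eqref{e.schur}, interchanging deletion and contraction on $S$ produces the same minor. So for each $e\in S$, both $D\backslash e$ and $D/e$ have this minor.

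If $D$ is $N$-fragile, apply this to a minor isomorphic to $N$. No such $S$ exists, so $A$ is $t$-lettered for some $t$ depending only on $\F$ and $|E(N)|$. In particular its linear rank-width is at most $t$. Label the elements by membership of $X$. Labelled principal submatrices then give minors, so Lemma~\ref{l.higman} shows that these delta-matroids are well-quasi-ordered. This proves (1).

Now let $D$ be an intertwine, with minors isomorphic to $N_1$ and $N_2$ on sets $Q_1$ and $Q_2$. Apply the first paragraph to a minor on $Q=Q_1\cup Q_2$ that contains the copy of $N_1$. If $S$ existed, then for $e\in S$ both $D\backslash e$ and $D/e$ would contain $N_1$. As $e\notin Q_2$, one of them would also contain $N_2$, contrary to minimality. So the intertwines have representations with boundedly many letters, and are well-quasi-ordered as before. They form an antichain, so there are finitely many.
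\end{proof}

An excluded minor for the union of two minor-closed classes is an intertwine of an excluded minor for each. This gives the following.

\begin{corollary}
If two minor-closed classes of delta-matroids each have finitely many $\F$-representable excluded minors, then so does their union.
\end{corollary}

Finally, we return to graphs. Let $G$ have a vital linkage of $k$ paths, and join a new vertex to their ends by a set $Q$ of edges. The minor of the cycle matroid on $Q$ records which ends have been identified. Any spanning forest that identifies the same ends contains a linkage, and so is the given one. Theorem~\ref{t.main} therefore applies to a binary representation, and shows that $M(G)$ has bounded path-width. This recovers the vital linkage theorem in its matroid form.

\begin{thebibliography}{99}

\bibitem{Bou} A. Bouchet, Representability of $\triangle$-matroids, in \emph{Combinatorics (Eger, 1987)}, Colloq. Math. Soc. J\'anos Bolyai 52 (1988) 167--182.

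\bibitem{BH} R. Brijder and H. J. Hoogeboom, Quaternary bicycle matroids and the Penrose polynomial for delta-matroids, preprint.

\bibitem{CGKTW} D. Cavallaro, M. Gorsky, S. Kreutzer, D. M. Thilikos and S. Wiederrecht, Optimal bounds for the $k$-disjoint paths problem, arXiv:2605.14902.

\bibitem{CMNR1} C. Chun, I. Moffatt, S. D. Noble and R. Rueckriemen, Matroids, delta-matroids and embedded graphs, arXiv:1403.0920.

\bibitem{CMNR2} C. Chun, I. Moffatt, S. D. Noble and R. Rueckriemen, On the interplay between embedded graphs and delta-matroids, arXiv:1602.01306.

\bibitem{GGW} J. Geelen, B. Gerards and G. Whittle, Solving Rota's conjecture, \emph{Notices Amer. Math. Soc.} 61 (2014) 736--743.

\bibitem{GH} J. Geelen and F. Hoersch, Matroid fragility and relaxations of circuit hyperplanes, \emph{J. Combin. Theory Ser. B} (2019).

\bibitem{Hig} G. Higman, Ordering by divisibility in abstract algebras, \emph{Proc. London Math. Soc.} (3) 2 (1952) 326--336.

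\bibitem{KW} K. Kawarabayashi and P. Wollan, A shorter proof of the graph minor algorithm: the unique linkage theorem, in \emph{Proc. STOC 2010}, 687--694.

\bibitem{LO} D. Lee and S. Oum, Intertwining connectivities for vertex-minors and pivot-minors, arXiv:2106.03414.

\bibitem{MWZ} D. Mayhew, G. Whittle and S. H. M. van Zwam, Stability, fragility, and Rota's conjecture, \emph{J. Combin. Theory Ser. B} 102 (2012) 760--783.

\bibitem{Maz} F. Mazoit, A single exponential bound for the redundant vertex theorem on surfaces, preprint, 2013.

\bibitem{Oum} S. Oum, Rank-width and well-quasi-ordering of skew-symmetric or symmetric matrices, arXiv:1007.3807.

\bibitem{Pet} M. Petkov\v{s}ek, Letter graphs and well-quasi-order by induced subgraphs, \emph{Discrete Math.} 244 (2002) 375--388.

\bibitem{RS} N. Robertson and P. D. Seymour, Graph minors. XXI. Graphs with unique linkages, \emph{J. Combin. Theory Ser. B} 99 (2009) 583--616.

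\end{thebibliography}

\end{document}
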